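# Stability of 2-D compressible Couette flow through shock formation: the sharp exponent 5/8

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Couette flow for the two-dimensional isentropic compressible Navier–Stokes equations on $\mathbb T\times\mathbb R$ with small viscosity $\nu$. Li, Wang and Zhang proved stability under Sobolev perturbations of size $\nu$ and argued formally that this size is optimal. We prove global stability under Sobolev perturbations of size $\nu^\beta$ for every $\beta>5/8$, provided the $x$-averages of the density and normal velocity perturbations have size $\nu^{\beta+1/24}$. The exponent $5/8$ is sharp for the gradient to remain bounded by a positive power of $\nu$. In this range the sheared sound waves steepen into viscous shocks. The proof combines an Oleinik inequality for these waves with a linear estimate around a train of shocks, obtained by complex interpolation between two boosted energies.

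## 1. Introduction

We consider, on $\mathbb T\times\mathbb R$,
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P(\rho)=\mu\Delta u+(\mu+\mu')\nabla\operatorname{div}u .$$
Put $\nu=2\mu+\mu'$ and assume $c_0\nu\le\mu\le\nu$ for a fixed $c_0>0$. The pressure is smooth near $1$, with $P'(1)=1$ and $P''(1)>-2$. The last condition is genuine nonlinearity, and it holds for every convex pressure law.

The Couette flow is $\rho=1$, $u=(y,0)$. The perturbation $n=\rho-1$, $v=u-(y,0)$ solves
$$\begin{aligned}&(\partial_t+y\partial_x)n+\operatorname{div}((1+n)v)=0,\\&(\partial_t+y\partial_x)v+v^2e_1+v\cdot\nabla v+\nabla h(n)=\rho^{-1}\big(\mu\Delta v+(\mu+\mu')\nabla\operatorname{div}v\big),\end{aligned}\tag{1.1}$$
where $h(n)=\int_1^{1+n}P'(\varrho)\,d\varrho/\varrho$. We write $\bar f$ for the $x$-average of $f$, and $f_{\ne}=f-\bar f$.

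### 1.1 Background and known results

The transition threshold problem [21, 2] asks for the smallest $\beta$ such that perturbations of size $\nu^\beta$ stay small. For incompressible flow on $\mathbb T\times\mathbb R$ in Sobolev spaces, the bound $\beta\le1/2$ of [3] was improved to $\beta\le1/3$ in [14, 22].

For compressible flow, Kagei [10] treated small Reynolds numbers. Antonelli, Dolce and Marcati [1] developed the linear theory at high Reynolds number, in which sound waves grow like $t^{1/2}$ until $t\sim\nu^{-1/3}$. The first nonlinear bound, $\beta\le11/3$, is due to Huang, Li and Xu [9]. The closest work to ours is that of Li, Wang and Zhang [12], who obtained $\beta\le1$ in $H^4$ and gave a formal argument for its optimality. More recently, the exponent $5/6$ was reached on $\mathbb R^2$ [17] and $3/2$ in three dimensions [13].

These results concern amplitudes at which sound waves do not break. Astrophysicists have derived, formally, Burgers equations for the breaking of sheared sound waves [7, 8]. We control the full viscous system through this process.

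### 1.2 Main result

Given a small $\sigma>0$, set
$$\epsilon=\nu^{5/8+3\sigma},\qquad T_0=\nu^{-1/4-\sigma},\qquad T_1=\nu^{-1/3-\sigma}.$$

**Theorem 1.1.** *For every sufficiently small $\sigma>0$ there are $s,\nu_0>0$ such that, if $\nu\le\nu_0$ and*
$$\|(n_{in},v_{in})\|_{H^s}\le\nu^{5/8+3\sigma},\qquad\|(\bar n_{in},\bar v^2_{in})\|_{H^s}\le\nu^{2/3+3\sigma},\tag{1.2}$$
*then (1.1) has a unique global $H^s$ solution. It satisfies*
$$\|(n,v^2)\|_{L^\infty}\le C\nu^{1/2+2\sigma},\qquad\|\nabla(n,v)\|_{L^\infty}\le\nu^\sigma,\qquad\|(n,v)_{\ne}\|_{L^\infty}\le C\min\{\nu^{1/2+2\sigma},t^{-2}\}$$
*for all $t$, and*
$$\|(n,v)_{\ne}(t)\|_{H^4}\le\nu^{10}e^{-c\nu^{1/3}(t-T_1)}\qquad(t\ge T_1).$$
*Moreover $\|(n,v^2,\nabla v)(t)\|_{L^\infty}\to0$ as $t\to\infty$.*

**Theorem 1.2.** *For such $\sigma$ there is a fixed profile in $H^\infty$, with zero $x$-average, such that $\epsilon$ times this profile satisfies (1.2) and, for small $\nu$, the solution obeys*
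$$\sup_t\|\nabla(n,v)(t)\|_{L^\infty}\ge\nu^{6\sigma}.$$

Call $\beta$ *admissible* if there are $s$ and $\sigma'>0$ such that, for small $\nu$, all data of $H^s$ norm at most $\nu^\beta$ give global solutions with $\|\nabla(n,v)\|_{L^\infty}\le\nu^{\sigma'}$. Letting $\sigma\to0$ in the two theorems gives the following.

**Corollary 1.3.** *Among perturbations with $\bar n_{in}=\bar v^2_{in}=0$, an exponent $\beta$ is admissible if and only if $\beta>5/8$. Without this restriction, the infimum of the admissible exponents lies in $[5/8,2/3]$.*

**Remark 1.4.** Formally, a sound wave has amplitude $\epsilon t^{1/2}$ and wave number $t$. It breaks at $t\sim\epsilon^{-2/5}$, with amplitude $\epsilon^{4/5}$. A viscous shock of that amplitude has slope $\epsilon^{8/5}/\nu$, which matches the background shear when $\epsilon=\nu^{5/8}$. The shocks also stabilize: our amplitude bound is smaller than the linear prediction $\epsilon\nu^{-1/6}$.

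**Remark 1.5.** The second condition in (1.2) concerns only plane sound waves, and we do not claim that it is sharp. We also do not claim that solutions break down when $\beta\le5/8$. In contrast with [12], the regularity $s$ is large, and stability is measured in the Lipschitz norm.

Below, $\|\cdot\|$ is the $L^2$ norm, $\|\cdot\|_{2,2}$ is the space-time $L^2$ norm, and $A\lesssim B$ means $A\le CB$ with $C$ independent of $\nu$.

## 2. Reformulation of the system and main strategy

### 2.1 New formulation

Let $d=\operatorname{div}v$ and $\omega=\nabla^\perp\cdot v$, where $(a,b)^\perp=(-b,a)$. The mean $\bar v^1$ may grow, so we put it into the transport operator:
$$D=\partial_t+(y+\bar v^1)\partial_x,\qquad D^{\pm\nu}=D\mp\tfrac\nu2\Delta,\qquad[\partial_y,D]=(1-\bar\omega)\partial_x .$$
Write $\tilde v=v-\bar v^1e_1=\nabla\phi+v_s$, where $\Delta\phi=d$ and $v_s=\nabla^\perp\Delta^{-1}\omega_{\ne}$. Then
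$$\begin{gathered}Dn+d+\operatorname{div}(n\tilde v)=0,\qquad Dd+\Delta n-\nu\Delta d=-\operatorname{div}\mathcal J,\\ D\omega+\operatorname{div}(\tilde v\omega)-d=\mu\Delta\omega-\operatorname{div}\mathcal V^\perp,\end{gathered}\tag{2.1}$$
where
$$\mathcal V=(\rho^{-1}-1)(\nu\nabla d+\mu\nabla^\perp\omega),\qquad\mathcal J=2(1-\bar\omega)v^2e_1+\tilde v\cdot\nabla\tilde v+\nabla(h(n)-n)-\mathcal V.$$
Define
$$N=n-\tfrac\nu2d,\qquad W=\omega+n-\mu d,\qquad U=(N,\nabla\phi,W),\qquad r=\tfrac12(N+\phi_y),\qquad l=\tfrac12(N-\phi_y).$$
Here $W$ is the good unknown of [1, 12], while $r$ and $l$ are the upward and downward sound waves. The symmetry $(x,y,v)\mapsto(-x,-y,-v)$ exchanges $r$ and $l$. Set
$$\gamma_0=\tfrac12P''(1),\qquad\gamma=\gamma_0+1>0,\qquad\gamma_1=\gamma_0-1,\qquad h_2=h''(0)=2\gamma_0-1,\qquad\mathcal B=2\partial_x^2\Delta^{-2}.$$
From (2.1),
$$\begin{aligned}&D^\nu N+\Delta\phi+\operatorname{div}(N\nabla\phi)=-\tfrac{\nu^2}4\Delta d+\operatorname{div}\mathcal G,\\&D^\nu\phi+N+\tfrac12|\nabla\phi|^2+\tfrac{h_2}2N^2+\mathcal B\omega=\mathcal F_0+\Delta^{-1}\operatorname{div}\mathcal F,\\&DW+\operatorname{div}(\tilde vW)-\mu\Delta W=\operatorname{div}\mathcal H,\end{aligned}\tag{2.2}$$
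with $\omega=W-N+(\mu-\frac\nu2)d$ and
$$\begin{aligned}\mathcal G&=\tfrac\nu2(\mathcal J-d\nabla\phi)-nv_s,&\mathcal F_0&=-v_s\cdot\nabla\phi-\tfrac12|v_s|^2-\big(h(n)-n-\tfrac{h_2}2N^2\big),\\\mathcal H&=\mu(\mu-\nu)\nabla d+\mu\mathcal J-\mu d\tilde v-\mathcal V^\perp,&\mathcal F&=\mathcal V-\omega_{\ne}\tilde v^\perp-\bar\omega\nabla^\perp\phi+2\bar\omega v_s^2e_1.\end{aligned}$$

### 2.2 Frequencies and parameters

The field $Z=\partial_y+t\partial_x$ commutes with $\partial_t+y\partial_x$. The frequencies of $\partial_x,\partial_y,Z$ are $k,\eta,\xi=\eta+kt$. Put
$$p=k^2+\eta^2,\qquad\vartheta=|k|p^{-1/2}.$$
We fix, in this order, $\sigma$, then $\delta\ll\sigma$, then $M$ large, then $s$ large, and finally $\nu_0$. Set
$$\Lambda=\nu^{-1/2-\delta},\qquad\lambda=\nu^{-1/4-\delta}.$$
We write $A\preceq B$ if $A\le\nu^{-C\delta}B$ with $C$ independent of $\delta,M,s$. Constants depending on those parameters are absorbed in this notation.

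A term is *negligible* if it is $O(\nu^{M/3})$, together with the finitely many derivatives that we use. Such terms are omitted in Sections 7, 8 and 10.

### 2.3 Main strategy

The time integral of the gradient is a negative power of $\nu$, so Gronwall's inequality is useless. We replace it by two estimates that support each other.

- **Maximum principles.** While $|\xi|\ll t$, the waves $r,l$ solve Burgers equations with small errors. This gives Oleinik's inequality [16] $r_y\lesssim1/t$, the decay $t^{-2}$, and a bound on $Z\phi$.

- **A linear estimate around the shocks.** To keep $|\xi|\ll t$ we need a linear estimate with only polynomial loss. Following Tadmor [20] (see also [4]), we use the one-sided bound in the backward adjoint problem, with weights in the spirit of [6]. The shear conserves the wave action, which is nonlocal and interacts badly with shocks. We reach it by Stein interpolation [19] between two local energies.

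We also use normal forms [18] and finite-difference commutators as in [5].

## 3. Fourier multipliers and some useful lemmas

### 3.1 The multipliers

For a time scale $T$, define
$$\mathfrak d_0=1_{k\ne0}\Big(\frac{|k|}p+\frac{\nu^{1/3}}{1+\nu^{2/3}p}\Big),\qquad\mathfrak d=\frac1T+\nu p+\mathfrak d_0,\qquad G(k,\eta)=\int_0^\eta\mathfrak d_0\,d\eta'.$$
Then $\mathfrak d_0\lesssim\vartheta$. For $k\ne0$ we have $\mathfrak d\gtrsim\nu^{1/3}$ and $|\partial_\eta^iG|\lesssim p^{-i/2}$. The function $G$ plays the role of the bounded weights of [2, 1, 12].

### 3.2 Some useful lemmas

Every bootstrap argument below includes the assumptions
$$|n|\le\nu^{1/2},\qquad|\nabla(n,v)|\le1,\qquad\|(n,\tilde v,\omega)\|\le1.\tag{3.1}$$

**Lemma 3.1.** *Under (1.2) and (3.1),*
$$\|\nabla^s(n,v)\|\le C_s\nu^{-s/2},\qquad\|\partial_x(n,v)\|_{H^j}\le C_s\nu^{-j(1+\delta)/2}\,\Xi(t)\quad(j\le s/2),$$
*where $\Xi(t)=e^{-t}+\sup_{\tau\le t}e^{-(t-\tau)}\|\partial_x(n,v)(\tau)\|$.*

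*Proof.* Suppose $|\nabla(\rho,u)|\le\Gamma$, where $\nu\le\Gamma\le2$, and let $j\ge2$. As in [15], set
$$E_j=\int\big(h'(n)|\nabla^jn|^2+\rho|\nabla^jv|^2+K\Gamma\,\nabla^{j-1}v\cdot\nabla^jn\big).$$
By Moser's inequalities the hyperbolic commutators are $O(\Gamma\|\nabla^j(n,v)\|^2)$. The viscous ones are $O(\nu\Gamma\|\nabla^j(n,v)\|\|\nabla^{j+1}v\|)$. The cross term dissipates $K\Gamma\|\nabla^jn\|^2$. Hence, for $K$ large,
$$\frac d{dt}E_j+2\Gamma E_j+c\nu\|\nabla^{j+1}v\|^2\le C_j\Gamma\|\nabla^{j-1}v\|_{H^1}^2.\tag{3.2}$$
Taking $\Gamma=2$ and interpolating the right side gives the first bound.

Interpolation with (3.1) then gives $|\nabla^i(n,v)|\lesssim\nu^{-(i-1)(1+\delta)/2}$ for $1\le i\le s-3$. Repeat the computation for $V=\partial_x(n,v)$, which solves the linearized system. Its commutators are bounded by $\|\nabla^jV\|+\nu^{-j(1+\delta)/2}\|V\|$, and the second bound follows. ∎

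Thus the frequencies $p^{1/2}>\Lambda$ contribute $O(\nu^{3M})$ to $U$ and $O(\nu^{3M}\Xi)$ to $U_{\ne}$. Up to these errors each derivative costs at most $\Lambda$, in $L^2$ and in $L^\infty$. Note that $\nu\Lambda^2\preceq1$.

**Lemma 3.2.** *Let $\alpha\in\{0,1\}$, and let $\mathsf M$ be a multiplier on nonzero modes with $|\partial_\eta^i\mathsf M|\lesssim p^{-(i+\alpha)/2}$ for $i\le3$. Then*
$$|\langle[\mathsf M,\bar v^1\partial_x]f,g\rangle|\lesssim\|\bar\omega\|_\infty\big(\|\vartheta^\alpha f\|\|g\|+\|f\|\|\vartheta^\alpha g\|\big).$$

*Proof.* Fix $k$ and split $\mathsf M$ into dyadic pieces $p^{1/2}\sim R\ge|k|$. The kernel of a piece has first moment $O(R^{-1-\alpha})$, so its commutator has norm $O(|k|R^{-1-\alpha}\|\bar\omega\|_\infty)$. At least one of $f,g$ enters at frequency $\sim R$. Sum over $R$. ∎

**Lemma 3.3.** *If $|E|\le A$ and $E_{yy}\le w$ with $w\ge0$, then*
$$\|E_yf\|^2\lesssim A\|\sqrt wf\|^2+A^2\|f_y\|^2.$$

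*Proof.* We have $\int E_y^2f^2=\int(A-E)E_{yy}f^2+2\int(A-E)E_yff_y$, and $0\le A-E\le2A$. ∎

## 4. Construction of the energy functional

Let $I=[t_0,t_1]$ have length at most $T$, where $T_*\le T\le T_1$ and $T_*=T_*(C_0)$ is a large constant. Put
$$w=|r_y|+|l_y|+1/T.$$
We assume (3.1) and, on $I$,
$$\begin{gathered}|U|\le C_0\nu^{1/2+2\sigma},\quad|r|+|l|\le C_0T^{-2},\quad|\phi_x|+|v_s|\le\nu^{1/2+\sigma}/T,\quad|W|\le\nu^{5/8+\sigma},\\ r_y\le C_0/T,\quad-l_y\le C_0/T,\quad|r_x|+|l_x|\le C_0w/T,\\|(D^\nu+\partial_y)r|+|(D^\nu-\partial_y)l|\le C_0w/T^2.\end{gathered}\tag{4.1}$$
In particular $a:=\sup_I\|U\|_\infty$ satisfies $aT^{3/2}\le\nu^{1/9}$.

We use a smooth dyadic decomposition $f_j=P_jf$ in three cases.

- **(I)** $T\le T_0$, and either $I\subset[T,2T]$, or $T=T_*$ and $I\subset[0,T]$. The piece $P_j$ has $|(k,\xi)|\sim2^j$. We assume $|U|+|(\partial_x,Z)(U,v)|\le\nu^{\sigma/5}T^{-2}$.

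- **(II)** $T\ge T_0$ and $I\subset[T,2T]$. The piece $P_j$ has $|\xi|\sim2^j$. We assume that $r=r^0(t,y)+r'$ and $l=l^0(t,y)+l'$, with $|r^0_y|+|l^0_y|\le\nu^{2/3}$. We also assume that, up to negligible terms, $Zr'=\partial_yq_+$ and $Zl'=\partial_yq_-$, with $|q_\pm|\le\nu^{3/4+5\sigma/2}$.

- **(III)** $T\ge\nu^{-1/3}$. The piece $P_j$, $j\ge0$, has $|k|\sim2^j$. We assume $|U_{\ne}|\le\nu$.

Let $\ell=1+2^j/T$ in (I) and (II), and $\ell=2^j$ in (III). On the $j$-th piece,
$$p^{1/2}\gtrsim\ell,\qquad|k|\lesssim\ell+p^{1/2}/T.\tag{4.2}$$
Define
$$\|(m,\psi)\|_*=\|(1+T\vartheta)^{-1/2}(p^{-1/2}m,\psi)\|,\qquad\|V\|_{\mathcal A}^2=\sup_I\|V\|_*^2+\int_I\|\mathfrak d^{1/2}V\|_*^2,$$
$$\|f\|_{\mathcal W}=\sup_I\|f\|+\|\mathfrak d^{1/2}f\|_{2,2}+\|\sqrt wf\|_{2,2}.$$
The energy of the $j$-th piece, at one time and on $I$, is
$$\mathsf e_j(t)=\|(N_j,\phi_j)\|_*+\frac{\|W_j\|}{(T\ell)^{1/2}},\qquad\mathsf e_j=\|(N_j,\phi_j)\|_{\mathcal A}+\frac{\|W_j\|_{\mathcal W}}{(T\ell)^{1/2}}.$$

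**Proposition 4.1.** *There is $j_0=j_0(M)$ with the following property. Let $j>j_0$ in (I), $2^j\ge\nu^{-1/4}$ in (II), and $j\ge0$ in (III). Then*
$$\mathsf e_j\le C\mathsf e_j(t_0)+\nu^{\sigma/6}\mathbf e_j+16^{-j}\mathcal Z,\qquad\mathbf e_j=\sum_{i\ge j-j_0}4^{i-j}\mathsf e_i.\tag{4.3}$$
*Here $C$ depends only on $C_0,c_0,P$. The error is $\mathcal Z=\nu^{2M}$ in (I) and (II), and $\mathcal Z=\nu^{2M}\sup_I\Xi$ in (III).*

The proof occupies Sections 5 and 6. We first record how the proposition is used.

**Corollary 4.2.** *Suppose that (I) holds on successive dyadic intervals up to $\min(t,T_0)$, and (II) from $T_0$ to $t\le T_1$, with a fixed $C_0$. Then the part of $U$ with $|(k,\xi)|\ge\nu^{-\delta}$ if $t\le T_0$, or with $|\xi|\ge\lambda$ if $t\ge T_0$, has $L^2$ norm at most $\nu^{M-C}$. The constant $C$ is independent of $M$.*

*Proof.* Multiply (4.3) by $8^j\min\{(2^j/\lambda_0)^{M/\delta},\nu^{-M}\}$, where $\lambda_0=1$ in (I) and $\lambda_0=\nu^{-1/4}$ in (II), and sum. The terms $\mathbf e_j$ are absorbed, apart from the low pieces, which contribute $\nu^{-C}$ by (3.1). Each of the $O(\log\nu^{-1})$ intervals costs a fixed factor. The weighted sum therefore stays below $\nu^{-C}$. ∎

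We now collect the tools for the proof. By (4.2), $p(1+T\vartheta)\lesssim p+T\ell p^{1/2}$. Also $\mathfrak d\ge(\nu p/T)^{1/2}$, and $\mathfrak d\ge\vartheta(T|k|)^{-1/2}$ for $k\ne0$. Comparing symbols gives
$$\|U_j\|_{2,2}\lesssim\mathsf e_j\min\{\nu^{-1/2}T^{1/2},\ \nu^{-1/2-\sigma}\ell^{1/2}\},\qquad\text{and in (I)}\quad\|U_j\|_{2,2}\lesssim T^{3/2}2^j\mathsf e_j,\tag{4.4}$$
$$\|p^{-1/2}U_j\|_{2,2}\lesssim\mathsf e_j\min\{T,\ \nu^{-1/8-\sigma/2}(T\ell)^{1/2}\}.\tag{4.5}$$
For the last bound, the acoustic part gives $T^{3/4}\ell^{1/4}$, the part $W_{\ne}$ gives $(T\ell)^{1/2}$, and $\bar W$ gives $2^{-j}T^{1/2}(T\ell)^{1/2}$. Since $\mathfrak d\preceq1$ below frequency $\Lambda$, the same bounds hold in $L^\infty_tL^2$ with $\preceq$. In (II) we also have
$$2^{-j}T^{1/2}\lesssim\ell^{-1/2}.\tag{4.6}$$
Write
$$\mathsf U=\sum_{i\ge j-j_0}\|U_i\|_{2,2},\qquad\mathsf Y=\sum_{i\ge j-j_0}\|p^{-1/2}U_i\|_{2,2}.$$
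These obey (4.4) and (4.5) with $\preceq$ and with $\mathbf e_j$ in place of $\mathsf e_j$. Moreover $\nu^{1/2}\mathsf U\preceq\mathsf Y$.

We expand functions of $n$ to order $6M$. The Taylor remainders and the frequencies above $\Lambda$ produce the term $\mathcal Z$, by Lemma 3.1, and are not mentioned again. In $P_j$ of a product, some factor has index $i\ge j-j_0$. We put that factor in $L^2$ and the others in $L^\infty$.

Finally, let $f_\ge=\sum_{i\ge j-10}f_i$ and $f_<=f-f_\ge$. Let $\tau_h$ denote translation along the fields defining $P_j$, and $\delta_h=\tau_h-1$. Then
$$[P_j,f]g=\int K_j(h)\,\delta_hf\,\tau_hg\,dh,\qquad f_\ge=-\int K_j'(h)\,\delta_hf\,dh,\tag{4.7}$$
with $L^1$-bounded kernels that decay rapidly for $|h|\gg2^{-j}$.

## 5. Energy estimate of the compressible part

Let $c=1+\gamma_0N$ and $z=r-l$. The model system is
$$D^\nu m+\operatorname{div}(c\nabla\psi)+\partial_y(zm)=g_1,\qquad D^\nu\psi+cm+z\psi_y-\mathcal Bm=g_2.\tag{5.1}$$
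Its adjoint for the pairing $\int(m\psi^*-\psi m^*)$ is the same system with $D^{-\nu}$, solved backward in time.

### 5.1 The adjoint estimate

For $X=(m,\nabla\psi)$, put $\|X\|_T=\|(1+T\vartheta)^{1/2}X\|$ and
$$\|X\|_{\mathcal X}^2=\sup_I\|X\|_T^2+\int_I\big(\|\mathfrak d^{1/2}X\|_T^2+\|\sqrt wX\|^2\big).$$

**Lemma 5.1.** *Under (4.1), a solution of the adjoint system with source $f=(g_1,\nabla g_2)$ satisfies*
$$\|X\|_{\mathcal X}^2\lesssim\|X(t_1)\|_T^2+\int_I\|\mathfrak d^{-1/2}f\|_T^2.\tag{5.2}$$

*Proof.* In this proof a bar over $m,\psi,B$ denotes complex conjugation.

**Step 1. An analytic family.** Drop $\mathcal B$ and add to the right side
$$\tfrac\zeta2(\psi_x,\ \partial_x\Delta^{-1}m)+K_2(2-\zeta^2)\mathfrak d_0(m,\psi),\qquad\zeta=\zeta_1+i\tau,\quad|\zeta_1|\le1.$$
Without background, viscosity and damping, a Fourier mode solves
$$\dot m=\Big(1+\frac{i\zeta k}{2p}\Big)p\psi,\qquad\dot\psi=-\Big(1+\frac{i\zeta k}{2p}\Big)m,\qquad\dot\eta=-k.$$
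Let $A=m-\psi_y$ and $B=m+\psi_y$. For each mode put
$$e_0=\tfrac12(p|\psi|^2+|m|^2),\qquad e_0'=\tfrac12(p|\psi|^2-|m|^2),\qquad Q=\operatorname{Re}(i\bar m\psi),$$
$$\mathsf c=\frac{k\eta}{2p}\operatorname{Re}(m\bar\psi)=\frac{k\eta}{2p}\operatorname{Re}(A\bar\psi).$$
Direct differentiation gives
$$\dot e_0=\zeta_1kQ-\frac{k\eta}p(e_0+e_0'),\qquad\dot Q=\zeta_1\frac kpe_0,\qquad\dot{\mathsf c}=\Big(1-\frac{\tau k}{2p}\Big)\frac{k\eta}pe_0'+O(\vartheta^2|A||\psi|).\tag{5.3}$$

**Step 2. The line $\zeta_1=-1$.** In physical space let $e_0=\frac12|X|^2$ and $\pi=\operatorname{Re}(\bar m\psi_y)$. Take $K$ large, then $K_1$ large, and $b=K_1T^{-2}\le1/2$. Define
$$\mathcal Q_0=e_0-(1-b)\pi=\tfrac{2-b}4|A|^2+\tfrac b4|B|^2+\tfrac12|\psi_x|^2,$$
$$\mathcal Q=ce_0+z\pi-\theta\pi+2KN\mathcal Q_0-b^{-1}r^2(e_0+\pi),\qquad\theta=1-b+\gamma_1l-Kr.$$
Then $\mathcal Q-\mathcal Q_0=O(T^{-2})|X|^2$ and $|\mathsf c|\le\frac12\mathcal Q_0$ mode by mode. Hence $E=\int\mathcal Q+\sum_k\int\mathsf c\,d\eta$ is equivalent to $\int\mathcal Q_0$. In particular,
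$$\|X\|\lesssim TE^{1/2},\qquad\|\vartheta X\|\lesssim E^{1/2}.\tag{5.4}$$

The viscosity contributes $\nu\int\mathcal Q(\nabla X)$, and it turns $D$ into $D^\nu$ on the coefficients of $\mathcal Q$. Let $e=ce_0+z\pi$. The local energy and momentum identities show that the wave part of the equation contributes to the derivative of $\int(e-\theta\pi)$ the density
$$(D^\nu+\theta\partial_y)^{\rm coef}e-\pi D^\nu\theta-\big(e_0-|\psi_x|^2\big)\theta_y-\operatorname{Re}(\bar\psi_x\psi_y)\theta_x+O(T^{-2}w)|X|^2.$$
The superscript means that only $c$ and $z$ are differentiated. For the other two terms of $\mathcal Q$, we use that the leading $y$-fluxes of $e_0$ and $\pi$ are $\pi$ and $e_0-|\psi_x|^2$.

Substitute $D^\nu r=-r_y+O(w/T^2)$ and $D^\nu l=l_y+O(w/T^2)$. The total is
$$-r_y\mathcal Q_1+l_y\mathcal Q_2+\frac\nu{2b}|\nabla r|^2\big(|B|^2+|\psi_x|^2\big)+w\,O\big(T^{-2}|X|^2+T^{-1}|\psi_x||X|+K_1^{-1}|\psi_x|^2\big),$$
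where
$$\begin{aligned}\mathcal Q_1&=b(\gamma_0e_0+\pi)+K(\tfrac32-b)|A|^2+K(\tfrac12+b)|\psi_x|^2,\\\mathcal Q_2&=b(K-\tfrac{\gamma_1}4)|B|^2+\tfrac{(2-b)\gamma}4|A|^2+\big(K(2-b)+\tfrac{(2-b)\gamma_0+\gamma_1}2\big)|\psi_x|^2.\end{aligned}$$
The coefficient of $|B|^2$ in $\mathcal Q_1$ is $b\gamma/4>0$. So for large $K$ both forms are equivalent to $\mathcal Q_0$. The $O$-term is $O(K_1^{-1/2})w\mathcal Q_0$. By the one-sided bounds in (4.1), the first two terms are at least $(c'w-C/T)\mathcal Q_0$ for some $c'>0$.

The shear and $\zeta$ terms act on $\mathcal Q_0+\mathsf c$ according to (5.3), with $\pi=\eta Q$. At $\zeta_1=-1$ their main parts cancel, leaving
$$-bkQ-b\frac{k\eta}pe_0-\frac{\tau k^2\eta}{2p^2}e_0'+O(\vartheta^2|A||\psi|)=O\big(T^{-1}+(1+|\tau|)\mathfrak d_0\big)\mathcal Q_0.$$
Here we used $2e_0'=|\psi_x|^2-\operatorname{Re}(A\bar B)$. The $\mathfrak d_0$ term is absorbed by the damping for large $K_2$, since $\operatorname{Re}(2-\zeta^2)=1+\tau^2$.

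Three groups of terms remain:

- the shear, $\zeta$ and damping terms acting on $\mathcal Q-\mathcal Q_0$;
- the background terms acting on $\mathsf c$;
- the commutators with $\bar v^1\partial_x$.

The first two are $O((1+\tau^2)T^{-2}\|X\|\|\vartheta X\|)$. The third is $O(\|\bar\omega\|_\infty E)$, by Lemma 3.2 and the second expression for $\mathsf c$. By (5.4), when $f=0$,
$$\frac{dE}{dt}\ge c'\mathcal D-\frac{C(1+\tau^2)}TE,\qquad\mathcal D=\int\Big(\mathcal Q_0(\mathfrak d^{1/2}X)+w\mathcal Q_0+\frac\nu b|\nabla r|^2|B|^2\Big).\tag{5.5}$$

**Step 3. The source.** Write $f=T^{-1/2}f_1+(\nu p)^{1/2}f_2+\mathfrak d_0^{1/2}f_3$, with $\int\mathcal Q_0(f_i)\le F^2:=\int\mathcal Q_0(\mathfrak d^{-1/2}f)$. We claim that $f$ contributes $O(F\mathcal D^{1/2})$.

Only the variable coefficients of $\mathcal Q$, paired with $f_2$ or $f_3$, need comment. For $f_3$ we get
$$T^{-2}\|X\|\|\vartheta^{1/2}f_3\|\lesssim F(E/T)^{1/2}.$$
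For $f_2$, move the derivative onto the coefficient times $X$. The form $\mathcal Q$ is diagonal in $(A,B,\psi_x)$. Its $|B|^2$ coefficient has gradient $O(|\nabla r|+bw)$, and the other two have gradient $O(w)$. Since $\nu w\le1$, all resulting terms are controlled by $\mathcal D$.

**Step 4. Interpolation.** Integrating (5.5) backward gives a bound $e^{C(1+\tau^2)}$ on the line $\zeta_1=-1$. By the reflection symmetry, the same bound holds on $\zeta_1=1$ with $A$ and $B$ exchanged.

Let $\mathsf M_\zeta$ multiply $\hat m\pm ip^{1/2}\hat\psi$ by
$$\big(1\mp(1-b)\eta p^{-1/2}\big)^{(1-\zeta)/4}\big(1\pm(1-b)\eta p^{-1/2}\big)^{(1+\zeta)/4}.$$
On the two lines, $\|\mathsf M_\zeta X\|^2$ is equivalent to the respective energies. Consider the map
$$\big(\mathsf M_\zeta X(t_1),\ \mathfrak d^{-1/2}\mathsf M_\zeta f\big)\longmapsto\Big(\mathsf M_\zeta X(t),\ \mathfrak d^{1/2}\mathsf M_\zeta X,\ \sqrt w\,\big(b^{\frac{1+\zeta}4}A,\ b^{\frac{1-\zeta}4}B,\ \psi_x\big)\Big)$$
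between $L^2$ spaces. It is analytic. Its norm in the strip is at most $e^{C_\nu(1+\tau^2)}$, because the added terms are bounded operators.

Apply the three-lines theorem to this map times $e^{C\zeta^2}$. We get a bound at $\zeta=0$ independent of $\nu$ and $T$. Since $\mathsf M_0^2\sim\vartheta+1/T$, multiplying by $T$ gives (5.2) for the system with damping $2K_2\mathfrak d_0$ and without $\mathcal B$.

**Step 5. Removing the damping.** The operator $\mathcal B$ acts on $X$ with symbol $O(\mathfrak d_0)$. Treating it and the damping as sources, we obtain (5.2) on each $[t,t_1]$ with the extra term $\int_t^{t_1}\|\mathfrak d_0^{1/2}X\|_T^2$ on the right.

To bound this term we use the wave action, as in [1]. By (5.3) with $\zeta=0$, and also when $\mathcal B$ is present,
$$\frac d{dt}\big[p^{-1/2}(e_0+\mathsf c)\big]=O(\vartheta^2)\,p^{-1/2}e_0.\tag{5.6}$$
For $K_3$ large, set
$$\mathcal N=T\sum_{k\ne0}\int e^{-K_3\operatorname{sgn}(k)G}p^{-1/2}(e_0+\mathsf c)\,d\eta\lesssim\|X\|_T^2.$$
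The weight grows at rate $K_3|k|\mathfrak d_0$, which dominates the error in (5.6). The viscosity has the good sign.

The background terms are one derivative of $O(T^{-2})X$, so they contribute $O(T^{-1}\|X\|^2)$. By Lemma 3.2, $\bar v^1$ contributes $O(T\|\bar\omega\|_\infty\|X\|\|\vartheta X\|)=O(T^{-1}\|X\|_T^2)$. Since $\mathfrak d_0(1+T\vartheta)\lesssim T\vartheta\mathfrak d_0+1/T$,
$$\int_t^{t_1}\|\mathfrak d_0^{1/2}X\|_T^2\lesssim\|X(t_1)\|_T^2+\int_t^{t_1}\Big(\frac1T\|X\|_T^2+\|\mathfrak d^{-1/2}f\|_T\|\mathfrak d^{1/2}X\|_T\Big).$$
Young's and Gronwall's inequalities finish the proof. ∎

### 5.2 The nonlinear terms

Define the *cost* of a source $(g_1,g_2)$ as the supremum of $|\iint(g_1\psi^*-g_2m^*)|$ over $\|X^*\|_{\mathcal X}\le1$. By Lemma 5.1 and duality, solutions of (5.1) satisfy
$$\|(m,\psi)\|_{\mathcal A}\lesssim\|(m,\psi)(t_0)\|_*+\text{cost}.$$

**Lemma 5.2.** *The following sources have cost $\preceq\nu^{\sigma/5}\mathbf e_j$.*

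(a) *$(\operatorname{div}F_1,F_2)$ with $\|F\|_{2,2}\preceq\nu^{1/2+\sigma}T^{-1}\mathsf U+a\mathsf Y+2^{-j}a\mathsf U$. The last term is allowed only in (I) and (II).*

(b) *$(H_1,p^{-1/2}H_2)$ with $H$ localized to pieces adjacent to $j$ and $\|H\|_{2,2}\preceq a\mathsf U$.*

(c) *$(\operatorname{div}F_1,F_2)$, where $F$ is an average as in (4.7) of products of $\delta_hr$ or $\delta_hl$ with translates of $U_\ge$ or $U_j$.*

*Proof.* For (a), use $\|X^*\|_{2,2}\le T^{1/2}$, the bounds (4.4)–(4.6), and $aT^{3/2}\le\nu^{1/9}$.

For (b), we have $\mathfrak d(1+T\vartheta)\ge\vartheta\gtrsim\ell/p$ when $k\ne0$. The cost is therefore $\preceq(\ell^{-1/2}+2^{-j}T^{1/2})a\mathsf U$, the second term coming from $k=0$. Apply (4.4) and (4.6).

For (c) in case (I), the cost is $\preceq2^{-j}\nu^{\sigma/5}T^{-3/2}\mathsf U$, and (4.4) applies. In (III) the source is of type (a).

In (II), the term $\delta_hr^0$ is handled like the last term of (a). For $r'$, let $E=\int_0^h\tau_{h'}q_+\,dh'$. Then $E_y=\delta_hr'$. By the one-sided bound, $E_{yy}=\tau_hr'_y-r'_y\le Cw$. Lemma 3.3 gives
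$$\|\delta_hr'\,f\|\lesssim(1+2^j|h|)\,\nu^{1/2+5\sigma/4}\ell^{-1/2}\big(\|\sqrt wf\|+\nu^{1/2}\|f_y\|\big),\tag{5.7}$$
because $2^{-j}\ell\lesssim\nu^{1/4}$. The same holds for $l'$. Taking $f=X^*$ and using (4.4), the cost is $\preceq\nu^{\sigma/4}\mathbf e_j$. ∎

Now put $(m,\psi)=(N_j,\phi_j)$ and apply $P_j$ to (2.2).

- The terms $\nu^2\Delta d$, $\mathcal G$, $\mathcal F_0$, $\nu\mathcal Bd$ are of type (a). In each of them, either the coefficient is $\preceq\nu+|v_s|$, or the $L^2$ factor is $v_s$.

- The term $\mathcal F$ is of type (b).

- The commutator $[P_j,\bar v^1]\partial_x$ gives the last term of (a). It vanishes in (III).

- For a symmetric bilinear product $\mathsf Q$,
$$P_j\mathsf Q(U,U)-2\mathsf Q(U,U_j)=[P_j,\mathsf Q(U+U_<,\cdot)]U_\ge-\mathsf Q(U_\ge,U_j).$$
By (4.7) this is of type (c), except for terms with coefficient $\phi_x$, which are of type (a).

- The source $\mathcal BW_j$ costs $O((T\ell)^{-1/2}\|W_j\|_{\mathcal W})$, since $k^4p^{-4}\lesssim(T\ell^2)^{-1}\mathfrak d^2\,T\vartheta$.

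Up to these sources, $(m,\psi)$ solves (5.1), but with $c$ replaced by $1+N$ in the first equation and by $1+h_2N$ in the second. We correct this by a normal form:
$$\tilde m=m+\tfrac{\gamma_1}2m',\qquad\tilde\psi=\psi-\tfrac{\gamma_1}2N_<\psi,\qquad m'=N_<m-d_<\psi.$$
In the next two identities we replace $\bar v^1$ by $\bar v^1_<$ inside $D$. This keeps the products localized and creates only errors of type (a). We have
$$D(N_<\psi)=m'-2N_<m+\big[(DN_<+d_<)\psi+N_<(D\psi+m)\big],$$
$$\begin{aligned}Dm'={}&\Delta(N_<\psi)-2\operatorname{div}(N_<\nabla\psi)\\&+\big[(DN_<+d_<)m+N_<(Dm+\Delta\psi)-(Dd_<+\Delta N_<)\psi-d_<(D\psi+m)\big].\end{aligned}$$
Since $1+\gamma_1=h_2-\gamma_1=\gamma_0$, the unbracketed terms turn both coefficients into $c$. The difference $N-N_<$ is of type (c).

By (2.1) and (2.2), $|DN_<+d_<|\preceq a$, and $Dd_<+\Delta N_<$ is the divergence of a field $\preceq a$. Also
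$$\|D\psi+m\|_{2,2}\preceq\mathsf Y,\qquad\|Dm+\Delta\psi\|_{2,2}+\|\nabla(D\psi+m)\|_{2,2}\preceq\mathsf U.$$
In the last two bracketed terms use $f\operatorname{div}F=\operatorname{div}(fF)-F\cdot\nabla f$. Both brackets are then of types (a) and (b).

The viscous and background terms of (5.1), applied to the correction, are of type (a), with bound $a\mathsf Y$. Finally,
$$m'=(N_<m+\nabla\phi_<\cdot\nabla\psi)-\operatorname{div}(\psi\nabla\phi_<).$$
Hence $\mathcal Bm'$ is of types (a) and (b), and by (4.4) and (4.5) the correction has $\mathcal A$-norm $\preceq\nu^\sigma\mathbf e_j$. We conclude that
$$\|(N_j,\phi_j)\|_{\mathcal A}\le C\mathsf e_j(t_0)+C(T\ell)^{-1/2}\|W_j\|_{\mathcal W}+\nu^{\sigma/5-C\delta}\mathbf e_j.\tag{5.8}$$

## 6. Energy estimate of the incompressible part

**Lemma 6.1.** *Under (4.1), if $Df+\operatorname{div}(\tilde vf)-\mu\Delta f=\operatorname{div}F+F'$, then*
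$$\|f\|_{\mathcal W}\lesssim\|f(t_0)\|+\nu^{-1/2}\|F\|_{2,2}+\|F'\|_{L^1L^2}.$$

*Proof.* In $\frac d{dt}\int(f/\rho)^2$, transport gives $\int d\,(f/\rho)^2$, and
$$d=r_y-l_y+\phi_{xx}\le-w+C/T.$$
The viscous commutator is absorbed up to $C\nu\|f\|^2$. This controls every part of the norm except $\mathfrak d_0$.

For that part, differentiate $\langle gf,f\rangle$ with $g=1_{k\ne0}k^{-1}G\,\chi(\eta/(Tk))$, where $\chi$ is a smooth cutoff equal to $1$ near $0$. We have $k\partial_\eta g=\mathfrak d_0+O(1/T)$ and $p^{1/2}|g|\lesssim T$. Since $|\tilde v|\lesssim T^{-2}$, transport contributes $O(\|f\|^2/T)$. So does $\bar v^1$, by Lemma 3.2. ∎

*Proof of Proposition 4.1.* The transport terms for $W$ equal $(\partial_t+y\partial_x)W+\operatorname{div}(vW)$, and
$$P_j(vW)=vW_j+[P_j,v]W_\ge+P_j(v_\sim W_<),\qquad v_\sim=\sum_{|i-j|\le3}v_i.$$
We show that each source contributes $\preceq\nu^{\sigma/5}(T\ell)^{1/2}\mathbf e_j$ in Lemma 6.1.

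*The term $\mathcal H$.* We have $\|\mathcal H_j\|_{2,2}\preceq\nu\mathsf U$. By (4.4), the gain is $\nu^{-\sigma}T^{-1/2}$, which suffices for $T\ge\nu^{-1/6}$. Otherwise we are in (I), and the geometric mean of the first and third bounds in (4.4) gives the gain $\nu^{1/4}T$.

*The commutator.* We use (4.7). In (I) we estimate the divergence in $L^1L^2$. Since $\nabla$ costs $T2^i$ on $W_i$, the gain is $\nu^{\sigma/5}$.

In (II), apply (5.7) to $\delta_h(r'-l')$, with $f=W_i$ after a translation. The rest of $\delta_hv$ is $O(\nu^{1/2+\sigma}/T+|h|\nu^{1/2+2\sigma})$. It is handled by $\|W_i\|_{2,2}\le T^{1/2}\|W_i\|_{\mathcal W}$ and (4.6). In (III) the same argument applies, since $|\delta_hv|\preceq\nu$.

*The term $v_\sim W_<$.* The part $\nabla^\perp\Delta^{-1}\omega_\sim$ gives a flux of size $\|W\|_\infty\mathsf Y$. By (4.5),
$$\nu^{-1/2}\|W\|_\infty\mathsf Y\preceq\nu^{\sigma/2}(T\ell)^{1/2}\mathbf e_j.\tag{6.1}$$
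For the part $\nabla\phi_\sim$, let $Y=\nabla\Delta^{-1}n_\sim$ and $\Theta=P_j(W_<Y)$. The mass equation, together with
$$[D,\Delta^{-1}]=\Delta^{-1}\big(\partial_y(1-\bar\omega)+(1-\bar\omega)\partial_y\big)\partial_x\Delta^{-1},$$
gives $\|DY+\nabla\phi_\sim\|_{2,2}\preceq\mathsf Y$. Moreover $|DW_<|\preceq\nu^{5/8+\sigma}$, and the operators $\mu\Delta$, $\operatorname{div}(\tilde v\,\cdot)$, $[D,P_j]$ have size $\preceq1$.

Thus $W_j-\operatorname{div}\Theta$ solves the equation with this part removed, up to a flux $\preceq\nu^{5/8+\sigma}\mathsf Y$. Both that flux and $\|\operatorname{div}\Theta\|_{\mathcal W}$ are bounded as in (6.1).

Therefore
$$\|W_j\|_{\mathcal W}\le C\|W_j(t_0)\|+\nu^{\sigma/5-C\delta}(T\ell)^{1/2}\mathbf e_j.$$
Together with (5.8), this is (4.3). ∎

## 7. Estimates before the shocks

Define
$$r^0=\tfrac12(\bar n_{in}+\bar v^2_{in})(y-t),\qquad l^0=\tfrac12(\bar n_{in}-\bar v^2_{in})(y+t),\qquad r'=r-r^0,\qquad l'=l-l^0.$$

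**Proposition 7.1.** *The solution exists on $[0,T_0]$, and its part with $|(k,\xi)|\ge\nu^{-\delta}$ is negligible. In both $L^2$ and $L^\infty$,*
$$U\preceq\epsilon\langle t\rangle^{1/2},\qquad W\preceq\epsilon,\qquad(\bar r',\bar l')\preceq\nu^{\sigma/2}T_0^{-3}.$$

*Proof.* Assume (3.1), that the tail is at most $\nu^{M/2}$ in $L^2$, and that
$$\|W\|\le\nu^{-\sigma/4}\epsilon,\qquad\|U\|\le\alpha(t):=\nu^{-\sigma/4}\epsilon\langle t\rangle^{1/2}.$$
Note that $\alpha\lesssim\nu^{\sigma/4}T_0^{-2}$. On the remaining frequencies, $L^\infty$ norms are $\preceq L^2$ norms, $(\partial_x,Z)\preceq1$ and $\nabla\preceq\langle t\rangle$. For $k\ne0$ we also have $p^{-1/2}\preceq\langle t\rangle^{-1}$.

By (2.2), $(D^\nu+\partial_y)r\preceq\alpha/\langle t\rangle+\langle t\rangle\alpha^2+\nu\alpha$, and likewise for $l$. So (4.1) and (I) hold with $C_0=1$, and Corollary 4.2 improves the tail.

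Since $\int\|d\|_\infty\,dt\le1$ and $\|\operatorname{div}\mathcal H\|\preceq\nu\alpha$, we get $\|W\|\lesssim\epsilon$. The equation for $\bar v^1$ gives $|\bar v^1|\preceq\langle t\rangle\alpha$.

Thus $(N,\nabla\phi)_{\ne}$ solves the system of (5.6), with viscous damping and a source
$$\|f\|\preceq\langle t\rangle\alpha^2+\nu\alpha+\langle t\rangle^{-3}\|W\|.$$
Along each mode $\int\vartheta^2dt\le\pi$. As $\epsilon T_0^{5/2}=\nu^{\sigma/2}$,
$$\|(N,\nabla\phi)_{\ne}\|\preceq\langle t\rangle^{1/2}\Big(\epsilon+\int_0^t\langle\tau\rangle^{-1/2}\|f\|\,d\tau\Big)\preceq\epsilon\langle t\rangle^{1/2}.\tag{7.1}$$
On the zero mode $\partial_y\preceq1$, so $\|(\partial_t+\partial_y)\bar r'\|\preceq\alpha^2+\nu\alpha$, and similarly for $\bar l'$. This improves all the assumptions. ∎

## 8. Estimates through the shocks

For $t\ge T_0$ and $|\xi|\lesssim\lambda\ll t$, we invert $\partial_y=-t\partial_x(1-(t\partial_x)^{-1}Z)$ on nonzero modes by a Neumann series. Both $\partial_y^{-1}$ and $\partial_x\partial_y^{-1}$ then have norm $O(1/t)$ in $L^2$ and in $L^\infty$. Define, after a smooth cutoff to $|\xi|\lesssim\lambda$,
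$$\mathcal R=\partial_y^{-1}Z=1+t\partial_x\partial_y^{-1},\qquad q_+=\mathcal Rr',\qquad q_-=\mathcal Rl'.$$
The operator $\mathcal R$ is the identity on the zero mode and has norm $O(\lambda/t)$ on the other modes.

**Proposition 8.1.** *The solution exists on $[T_0,T_1]$, its part with $|\xi|\ge\lambda$ is negligible, and*
$$r_y,\ -l_y\le\frac{C_1}t,\qquad|r|,\ |l|\le\frac{C_2}{t^2},\qquad|q_\pm|\le\nu^{-\sigma/2}T_0^{-3},\qquad|W|\le\nu^{5/8+\sigma}.\tag{8.1}$$
*The nonzero modes are negligible on $[\frac34T_1,T_1]$. At $t=T_1$,*
$$\|(\bar n,\bar v^2)\|_\infty\lesssim\nu^{2/3+3\sigma},\qquad\|(\bar n,\bar v^2)\|\le\nu^{1/2+3\sigma},\qquad\|W\|_\infty\preceq\epsilon,\qquad\|W\|\le\nu^{1/4}.\tag{8.2}$$

We take (3.1), (8.1) and a tail bound $\nu^{M/2}$ as bootstrap assumptions. They hold at $T_0$ by Proposition 7.1. By symmetry it suffices to treat $r$.

### 8.1 Reduction to a Burgers equation

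The assumptions give $\partial_x\preceq\Lambda/t$ and
$$|n|+|\tilde v|\lesssim t^{-2},\qquad|\phi_x|\lesssim t^{-3},\qquad|\omega|+t|v_s^1|+t^2|v_s^2|\lesssim T_0^{-2}.$$
Let $\mathcal E$ be the class of functions with frequencies $|\xi|\lesssim\lambda$, $p^{1/2}\lesssim\Lambda$, such that
$$\|F\|_\infty\preceq T_0^{-2}t^{-2},\qquad\|F\|\preceq\nu^\sigma t^{-1}(\|U\|+\epsilon).$$
The two facts we need are
$$\int_{T_0}^{T_1}\|F\|_\infty\,dt\preceq T_0^{-3},\qquad\Lambda\|F\|_\infty\preceq\nu^{2\sigma}t^{-2}.\tag{8.3}$$

From (2.2),
$$(D^\nu+\partial_y)r+\tfrac12(\phi_{xx}+\phi_x)+\partial_y\big(\tfrac\gamma2r^2+\gamma_1rl+\tfrac{\gamma_1}2l^2\big)+\tfrac{\nu^2}8\partial_y^3(r-l)\in\mathcal E.\tag{8.4}$$
Indeed, the omitted terms have the following sizes.

- $\mathcal F$, $\bar\omega\phi_x$, $\partial_y|v_s|^2$ and the quadratic terms with a factor $\nu$ are $\preceq T_0^{-2}t^{-2}$.
- $v_s\cdot\nabla n$, $\partial_y(v_s\cdot\nabla\phi)$, $\partial_x(N\phi_x)$, $\partial_y\phi_x^2$ and the cubic terms are $\preceq\Lambda T_0^{-2}t^{-4}$.
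- $\partial_y\mathcal B\omega$, $\nu\partial_xv^2$ and $\nu^2(\Delta^2-\partial_y^4)\phi$ are $\preceq\nu^{1/2}t^{-3}$.

Their $L^2$ bounds follow by putting one factor in $L^2$.

We have $\phi_x=\partial_x\partial_y^{-1}(r'-l')$, and
$$\partial_x\partial_y^{-1}r'=-\frac1t(1-\mathcal R)r',\qquad\partial_x^2\partial_y^{-1}r'=-\Big(\frac1t\partial_x+\frac1{t^2}Z\Big)r'+\frac1{t^2}Zq_+.$$
The last term lies in $\mathcal E$. Also $r_x=(Zr-r_y)/t$, with $|Zr|\lesssim\lambda t^{-2}=o(1/t)$. With (8.4), this verifies (4.1) and (II), with $C_0$ depending only on $C_1,C_2$. Corollary 4.2 now improves the tail bound.

Let $L_\pm=D\pm\partial_y$. By (8.4), $L_+r$ and $L_-l$ are $\preceq t^{-2}$. We use the identities
$$2\partial_yF=L_+F-L_-F,\qquad2rl_y=L_+(rl)-lL_+r-rL_-l.\tag{8.5}$$
Apply the first to $F=l^2$, $\partial_x\partial_y^{-2}l'$, $\partial_x^2\partial_y^{-2}l'$ and $\nu^2l_{yy}$. In each case both $F$ and $L_-F$ lie in $\mathcal E$. Hence every term of (8.4) that contains $l$, except $lr_y$, lies in $\mathcal E+L_+\mathcal E$.

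A term $L_+F$ is removed by adding $F$ to the unknown, because all the other operators in (8.4) preserve $\mathcal E$. Set
$$\mathcal L=D^\nu+\partial_y-\frac1{2t}\partial_x-\frac1{2t^2}Z.$$
The terms $\mathcal Lr^0$ and $(r,l)r^0_y$ lie in $\mathcal E$. So for each $\theta\in\{0,\frac12,1\}$ there is $R\in r'+\mathcal E$ with
$$\mathcal LR+\mathsf bR_y+\theta\gamma_1l_yR-\frac1{2t}(1-\mathcal R)R+\frac{\nu^2}8R_{yyy}\in\mathcal E,\qquad\mathsf b=\gamma r^0+\gamma R+\gamma_1l.\tag{8.6}$$

### 8.2 Pointwise bounds

**The one-sided bound.** Differentiate (8.6) with $\theta=0$ in $y$. By (8.5), the term $\gamma_1l_yR_y$ is removed by passing to $g=(1+\frac{\gamma_1}2l)R_y$. The commutator with $D$ is $(1-\bar\omega)(ZR-R_y)/t$. By (8.3), $g=r'_y+o(t^{-2})$ and
$$\mathcal Lg+\mathsf bg_y+\gamma g^2=\frac{3+o(1)}{2t}g-\frac{\nu^2}8g_{yyy}+o(t^{-2}).$$
At a positive maximum of $g$, Taylor's formula gives $|g_{yyy}|^2\le3|g_{yy}|\,\|\partial_y^4g\|_\infty$. Hence
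$$\tfrac{\nu^2}8|g_{yyy}|\le\tfrac\nu2|g_{yy}|+C\nu^3\Lambda^5t^{-2}=\tfrac\nu2|g_{yy}|+o(t^{-2}).$$
The maximum $g_*$ therefore satisfies $\dot g_*\le-\gamma g_*^2+2g_*/t+t^{-2}$, with $g_*(T_0)\le1/T_0$. It follows that $r_y\le C_1/(2t)$ for a constant $C_1=C_1(\gamma)$.

**The amplitude.** Now $r_x=(Zr-r_y)/t\ge-C_1t^{-2}$. Periodicity in $x$ gives $|r_{\ne}|\le2\pi C_1t^{-2}$. Also $\bar r=r^0+\bar q_+=o(t^{-2})$. This improves the second bound in (8.1) for $C_2=8\pi C_1$.

**The bound on $q_+$.** Take $\theta=1$, so that the nonlinear term is $\partial_y((\gamma r^0+\frac\gamma2R+\gamma_1l)R)$ modulo $\mathcal E$. Let $q=\mathcal RR$. We have $\mathcal R\partial_y=Z$ and $ZR=q_y$. Moreover,
$$[D,\mathcal R]R=\partial_x\partial_y^{-1}q-t\,\partial_x\partial_y^{-1}\big(\bar\omega\,\partial_x\partial_y^{-1}R\big)\in-\tfrac1t(1-\mathcal R)q+\mathcal E.$$
Since $t^{-1}\mathcal Rq_{\ne}\in\mathcal E$, applying $\mathcal R$ to (8.6) gives
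$$\mathcal Lq+\mathsf bq_y+\frac1{2t}(q-\bar q)+\gamma_1R\,\partial_yq_-+\frac{\nu^2}8q_{yyy}\in\mathcal E.$$
The term $R\,\partial_yq_-$ is removed as in (8.5). The dispersive term has time integral $\preceq\nu^{1/2}T_1\|q\|_\infty\le T_0^{-3}$. The term $q-\bar q$ has the good sign at both extrema. By the maximum principle and (8.3), $|q_+|\preceq T_0^{-3}$.

**The bound on $W$.** We have $(D+\tilde v\cdot\nabla-\mu\Delta)(W/\rho)\preceq\nu$. Thus $|W|\preceq\epsilon+\nu T_1\preceq\epsilon$.

These bounds also give $|n|\lesssim\nu^{1/2+2\sigma}$ and $|\nabla(n,v)|\preceq\nu^{2\sigma}$.

### 8.3 Energy bounds

Take $\theta=\frac12$ in (8.6) and multiply by $R$. The terms containing $l$, the cubic term and the dispersive term integrate to zero. Hence
$$\frac d{dt}\|R\|\le\frac{1+o(1)}{2t}\|R\|+o(t^{-1})(\|U\|+\epsilon).$$
The estimate of $\int W^2/\rho$ gives $\|W\|\preceq\epsilon+(\nu t)^{1/2}\sup_{\tau\le t}\|U\|$. Therefore $\|U\|\preceq\epsilon T_0^{-1/2}t$, which closes the bootstrap.

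On the zero mode $\partial_y$ costs only $\lambda$, so
$$\frac d{dt}\|(\bar n,\bar v^2)\|\preceq\lambda t^{-2}\|U\|.$$
Since $\lambda\epsilon T_0^{-1/2}\preceq\nu^{1/2+7\sigma/2}$, we obtain (8.2).

Finally, let $V=(N,\nabla\phi)_{\ne}$. On $[T_1/2,T_1]$, the system (2.2) gives
$$\begin{aligned}\frac d{dt}\|V\|^2+c\nu\|\nabla V\|^2&\le\frac Ct\|V\|^2+\frac C{t^2}\|V\|\|\nabla V\|+\nu^{1/2}\|V\|\|W_{\ne}\|,\\\frac d{dt}\|W_{\ne}\|^2+c\nu\|\nabla W_{\ne}\|^2&\le\frac1t\|W_{\ne}\|^2+\nu^{1/4}\|V\|^2.\end{aligned}$$
Here $\|\nabla f_{\ne}\|\ge\frac t2\|f_{\ne}\|$ and $\nu t^3\sim\nu^{-3\sigma}$. So $\|V\|^2+\nu^{1/4}\|W_{\ne}\|^2$ decays at rate $c\nu t^2$, and it is negligible after $\frac34T_1$. This proves Proposition 8.1. ∎

## 9. Estimates for large time

Let $V=(\bar n,\bar v^2)$, $a_*=\nu^{2/3+\sigma}$ and $\epsilon_*=\nu^{1/2+3\sigma}$.

**Proposition 9.1.** *The solution is global. For some $c>0$ and all $t\ge T_1$,*
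$$|V|\le a_*,\qquad|V_y|\le\nu^{1/3+\sigma/2},\qquad|\bar W|\le\nu^{5/8+2\sigma},\qquad\Xi(t)\le\nu^{M/4}e^{-c\nu^{1/3}(t-T_1)}.\tag{9.1}$$

*Proof.* Assume (3.1) and (9.1). We improve each bound.

**Step 1. The nonzero modes.** Take $T=K\nu^{-1/3}$. For small $\nu$, (4.1) and (III) hold with $C_0=1$. Let $\mathsf N(t)=\sum_j8^j\mathsf e_j(t)$. Since $\mathfrak d\gtrsim\nu^{1/3}$, Proposition 4.1 gives
$$\sup_I\mathsf N+\nu^{1/6}\|\mathsf N\|_{L^2(I)}\le C\mathsf N(t_0)+C\mathcal Z,$$
with $C$ independent of $K$. Restart from a time in $I$ at which $\mathsf N$ is smallest. This gives
$$\mathsf N(t_0+T)\le CK^{-1/2}\mathsf N(t_0)+C\mathcal Z.$$
Fix $K$ with $CK^{-1/2}\le e^{-2}$, and let $c=1/K$. We have $\mathsf N(T_1)\le\nu^{M/3-C}$ and $\|\partial_x(n,v)\|\le\nu^{-C}\mathsf N+\nu^M\Xi$. Iteration improves the last bound in (9.1).

**Step 2. Energy of the plane waves.** The pair $V$ solves the one-dimensional Navier–Stokes system with a force quadratic in the nonzero modes. By Lemma 3.1 this force is negligible and integrable in time, so we omit it.

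The energy identity and Kanel's identity [11] give
$$\sup_t\|V\|+\nu^{1/2}\|V_y\|_{2,2}\lesssim\epsilon_*.$$
Kanel's identity is the energy identity with velocity $\bar v^2+\nu\bar n_y/\bar\rho^2$, whose dissipation is $\nu\int P'(\bar\rho)\bar n_y^2/\bar\rho^2$.

This system has no shear, so (3.2) holds with $\Gamma=\nu^{1/3}$. At $T_1$ the frequencies are at most $\lambda$. Hence, for $j\le J$ with $\delta^{-1}\ll J\ll M$,
$$\sup_t\|\partial_y^jV\|+\nu^{1/2}\|\partial_y^{j+1}V\|_{2,2}\lesssim\nu^{-j/3}\epsilon_*.\tag{9.2}$$
In particular each derivative of $V$ costs $\preceq\nu^{-1/3}$, up to an error $O(\nu^{10})$. This improves the bound on $V_y$.

**Step 3. Amplitude of the plane waves.** Let $\kappa\ge2+1/\sigma$ be even, and put $V_\pm=\frac12(\bar n\pm\bar v^2)$.

Entropies $S(\rho,v)$ of the one-dimensional Euler system solve $\rho S_{\rho\rho}=h'S_{vv}$. The solution with $S=2^{1-\kappa}v^\kappa$ and $S_\rho=0$ at $\rho=1$ is a polynomial in $v$ with smooth coefficients. It satisfies
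$$S=V_+^\kappa+V_-^\kappa+O(|V|^{\kappa+1}).$$
Consider
$$\int S\,dy+\frac{\kappa\nu}4\int\big(V_+^{\kappa-1}\partial_yV_--V_-^{\kappa-1}\partial_yV_+\big)\,dy.$$
The diagonal viscous terms are dissipative. The derivative of the second integral cancels the cross terms $-\frac{\kappa\nu}2\int V_\pm^{\kappa-1}\partial_y^2V_\mp$. After integration by parts, what remains is bounded by
$$C\int\big(\nu|V|^{\kappa-1}|V_y|^2+\nu^2|V|^{\kappa-2}|V_y||V_{yy}|\big)\,dy.$$
By (8.2) and (9.2), $\|V\|_{L^\kappa}^\kappa\lesssim\nu^{2/3}a_*^{\kappa-2}\epsilon_*^2$. Bernstein's inequality then gives
$$\|V\|_\infty^\kappa\preceq\nu^{-1/3}\|V\|_{L^\kappa}^\kappa+\nu^{10\kappa}\lesssim\nu^{4\sigma}a_*^\kappa,$$
which improves the bound on $V$.

**Step 4. The mean of $W$.** The function $\varpi=\bar W/\bar\rho$ solves
$$\bar\rho(\varpi_t+\bar v^2\varpi_y)=\mu\varpi_{yy}+F_y,\qquad|F|\lesssim\nu^2|V_{yy}|+\nu^{3/2}(|V_y|+|\varpi_y|).$$
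Let $A=\|\varpi(T_1)\|_\infty\preceq\epsilon$, and test with $(|\varpi|-A)_+\operatorname{sgn}\varpi$. By (9.2), $\|(|\varpi|-A)_+\|^2\lesssim\nu\epsilon_*^2\le\nu^2$. Since $|\varpi_y|\le1$, we get $|\varpi|\le A+C\nu^{2/3}$.

Testing with $\varpi$ bounds $\sup_t\|\varpi\|+\nu^{1/2}\|\varpi_y\|_{2,2}$ by $C\nu^{1/4}$. This improves (3.1) and the rest of (9.1). ∎

## 10. Proof of the main results

**Proof of Theorem 1.1.** Local existence and uniqueness in $H^s$ are standard in the coordinates $(x-ty,y)$. By Lemma 3.1 the solution continues while (3.1) holds. Propositions 7.1, 8.1 and 9.1 give global existence and the stated bounds.

The functions $V_y$ and $\varpi_y$ lie in $L^2_tL^2$ and are uniformly continuous in time with values in $L^2$. They therefore tend to zero in $L^2$. Interpolation with the uniform Sobolev bounds gives the last assertion. ∎

**Proof of Theorem 1.2.** Let $0\ne\hat f\in C_c^\infty(\mathbb R)$, and take
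$$n_{in}=\epsilon\operatorname{Re}(e^{ix}f(y)),\qquad v_{in}=-\nabla^\perp\Delta^{-1}n_{in}.$$
Normalize $f$ so that (1.2) holds. Then $W_{in}=0$ and $r^0=l^0=0$.

*Growth until $T_0$.* The inviscid linear solution satisfies $\partial_t\hat N=p\hat\phi$ and $\partial_t\hat\phi=-(1+2p^{-2})\hat N$, with $p=1+(\xi-t)^2$. So $Y=p^{-1/2}\hat N$ solves $\ddot Y+(p+O(p^{-1}))Y=0$. The Liouville–Green approximation gives, uniformly on the support of $\hat f$,
$$\hat N=\epsilon t^{1/2}\Big(\sum_\pm\alpha_\pm(\xi)e^{\pm i(\Phi(t)-\xi t)}+o(1)\Big).$$
Here $\Phi$ is real, and the $\alpha_\pm$ are continuous and not both zero. In physical space these are two fixed profiles that move apart. Thus $\|N\|_\infty\gtrsim\epsilon t^{1/2}$ for the linear solution.

Apply (7.1) to the difference between the true and the linear solution, treating the viscosity as a source and using Proposition 7.1. At $T_0$ the difference is $\preceq\nu^{\sigma/2}\epsilon T_0^{1/2}$. After a reflection if necessary,
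$$|r(T_0,x_0,y_0)|\gtrsim\epsilon T_0^{1/2}=\nu^{\sigma/2}T_0^{-2}$$
at some point $(x_0,y_0)$.

*Dissipation.* Let $\chi=\operatorname{sech}(y-y_0-t+T_0)$ and $t_*=\nu^{-\sigma}T_0\le T_1$. Take $R$ from (8.6) with $\theta=\frac12$. At $T_0$ the frequencies satisfy $|(k,\xi)|\le\nu^{-\delta}$, while at $t_*$ we have (8.1). Hence
$$\int\chi R^2(T_0)\ge\nu^{\sigma+C\delta}T_0^{-4},\qquad\int\chi R^2(t_*)\lesssim\nu^{4\sigma}T_0^{-4}.$$
Multiply (8.6) by $\chi R$. We have $R(1-\mathcal R)R\ge-\frac14(\mathcal RR)^2$. This error, the class $\mathcal E$, the dispersive term and the derivatives of $\chi$ together contribute $O(\nu^{-C\sigma}T_0^{-5})$. The loss of energy must therefore be viscous:
$$\nu\int_{T_0}^{t_*}\!\!\int\chi\,r_y^2\ge\nu^{\sigma+C\delta}T_0^{-4}=\nu^{1+5\sigma+C\delta}.$$
The one-sided bound gives $|r_y|\le2C_1/t-r_y$, and so $\int\chi|r_y|\lesssim1/t$. Therefore $\sup|r_y|\ge\nu^{5\sigma+C\delta}$. Since $2r_y=n_y+v^2_y+O(\nu^{1/4})$ and $\delta\ll\sigma$, the theorem follows. ∎
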